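\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}

\title{Optimal regularity under the Cordes condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the optimal regularity of strong solutions of $\sum a_{ij}D_{ij}u=0$ when the coefficients are measurable and satisfy the Cordes condition. In every dimension $N\ge3$ the solutions belong to $C^{1/2}$ and to $W^{1,6}$, and we prove that neither exponent can be increased. In particular, the Cordes condition does not imply Lipschitz continuity. We also show that the stronger condition used by Cordes for $C^{1,\beta}$ estimates is not optimal.

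\bigskip\noindent
Mathematics subject classification (2020): 35J15, 35B65, 35B45, 26D10.

\noindent
Keywords: Cordes condition, measurable coefficients, H\"older regularity, weighted Calder\'on-Zygmund inequalities.
\end{abstract}

\section{Introduction}

In 1956, Cordes \cite{cordes} obtained a priori estimates for the equation
\begin{equation}\label{eq}
\sum_{i,j=1}^N a_{ij}(x)D_{ij}u=0\qquad\text{in }\Omega\subset\R^N
\end{equation}
which do not depend on the continuity of the symmetric matrix $a=(a_{ij})$, provided that its eigenvalues are not too scattered. Up to multiplication of $a$ by a positive function, his condition reads
\begin{equation}\label{C}
|a(x)-I|\le\kappa<1,
\end{equation}
where $|\cdot|$ is the Hilbert-Schmidt norm. He proved H\"older estimates for $u$ under (\ref{C}), and H\"older estimates for $\nabla u$ under the stronger assumption
\begin{equation}\label{C'}
\kappa<\kappa_N:=\sqrt{\frac{N+1}{2N-1}}.
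\end{equation}
Gradient estimates for coefficients close to the identity are also due to Nirenberg \cite{nir2}. When $N=2$, both conditions amount to uniform ellipticity and one recovers the $C^{1,\beta}$ estimates of Morrey and Nirenberg, see \cite{morrey}, \cite{nir1}.

In 1965, Talenti \cite{talenti} proved that the Dirichlet problem is uniquely solvable in $W^{2,2}$ under (\ref{C}), and that the constant $1$ is sharp for this purpose. Campanato \cite{campanato} extended the solvability to $W^{2,p}$ for $p$ close to $2$. Condition (\ref{C}) has since become the standard assumption for strong solutions with measurable coefficients, see \cite{mps}. It is used, for example, in the study of $p$-harmonic functions \cite{mw} and in the numerical analysis of Bellman equations \cite{ss}.

Later, Krylov and Safonov \cite{ks} proved H\"older estimates under uniform ellipticity alone, and Safonov \cite{safonov} showed that in $\R^3$ the exponent can then be arbitrarily small. His examples do not decide what happens under (\ref{C}). As far as we know, two questions have remained open for $N\ge3$. Does (\ref{C}) alone give a gradient bound, as it does in the plane? If not, what is the best H\"older exponent?

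In this paper we answer both questions. Cordes' method shows that under (\ref{C}) every solution belongs to $C^\alpha_{loc}\cap W^{1,p}_{loc}$ for some $\alpha>1/2$ and $p>6$. Our main result is that the values $1/2$ and $6$ are optimal in every dimension $N\ge3$. For each $1/2<\alpha<1$ we construct coefficients in $\R^3$ which satisfy (\ref{C}), and a non-zero solution $u\in W^{2,2}_{loc}$, smooth outside the origin, such that
$$
u(rOx)=r^\alpha u(x)
$$
for some $0<r<1$ and some orthogonal matrix $O$.

The construction rests on the following observation. If $t$ is the signed distance from a minimal surface with negative Gauss curvature and $\theta<1/2$, then $u=t^{1-\theta}$ satisfies $|\Delta u|<|D^2u|$ for small $t>0$. This inequality is the pointwise form of (\ref{C}). On a large piece of the helicoid such a steep layer can be cut off laterally without violating it. A second modification then concentrates the layer at a single point, with an arbitrarily small loss in the exponent.

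We also prove that $C^{1,\beta}$ regularity persists for some $\kappa>\kappa_N$. Hence the threshold for gradient bounds lies strictly between the two constants of Cordes. We do not compute this threshold.

The paper is organized as follows. Section 2 contains two weighted Calder\'on-Zygmund inequalities and the regularity results which follow from them. In Section 3 we state the main theorem and deduce it from the existence of a single compactly supported modification of the polynomial $x_1x_2$. This modification is constructed in Section 4. Appendix A contains the expression of the Hessian near the helicoid which is used there.

\bigskip\noindent
\textbf{Notation.} A solution is a real function $u\in W^{2,2}_{loc}$ which satisfies (\ref{eq}) almost everywhere. We write $B(x,\rho)$ for open balls, $B_\rho=B(0,\rho)$, and $x=\rho\omega$ with $\omega\in S^{N-1}$. The space of spherical harmonics of order $n$ is $\mathcal H_n$, with the norm of $L^2(S^{N-1})$, and $\lambda_n=n(n+N-2)$. The letters $C,c$ denote positive constants which may change from line to line.

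\section{Weighted Calder\'on-Zygmund inequalities and regularity}

Throughout this section $N\ge3$. The use of the weights $|x|^{3-N}$ and $|x|^{2-N}$ goes back to Cordes. We start from the identity
$$
|D^2v|^2-(\Delta v)^2=\Delta|\nabla v|^2-\sum_{i,j}D_{ij}(D_iv\,D_jv).
$$
If $\Psi$ is smooth and radial and $v\in C_c^\infty(\R^N)$, it gives
\begin{equation}\label{id}
\int\Psi\big(|D^2v|^2-(\Delta v)^2\big)
=\int (N-1)\frac{\Psi'}{\rho}\,v_\rho^2+\Big(\Delta\Psi-\frac{\Psi'}{\rho}\Big)\big(|\nabla v|^2-v_\rho^2\big).
\end{equation}

\subsection{The weight $|x|^{3-N}$}

\begin{lemma}\label{w3}
For every $v\in C_c^\infty(\R^N)$,
$$
\int|x|^{3-N}|D^2v|^2\le\int|x|^{3-N}(\Delta v)^2.
$$
\end{lemma}

\begin{proof}
Take $\Psi=(\rho^2+\eps^2)^{(3-N)/2}$ in (\ref{id}). Then $\Psi'\le0$ and
$$
\Delta\Psi-\frac{\Psi'}{\rho}=-(N-1)(N-3)\eps^2(\rho^2+\eps^2)^{-(N+1)/2}\le0 .
$$
Let $\eps\to0$.
\end{proof}

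\subsection{The weight $|x|^{2-N}$}

For a symmetric matrix $M$ set $E(M)=(\tr M)^2-\kappa_N^2|M|^2$. Condition (\ref{C'}) comes from the inequality $\int|x|^{2-N}E(D^2v)\ge0$. We show that the positive part of the integrand controls the whole Hessian. We pass to the cylinder $\R\times S^{N-1}$ and expand in spherical harmonics, as is done for weighted Rellich inequalities in \cite{cm} and \cite[Section 2]{mss}.

\begin{lemma}\label{w2}
There exists $\eps_N>0$ such that, for every $v\in C_c^\infty(\R^N)$,
$$
\eps_N\int|x|^{2-N}|D^2v|^2\le\int|x|^{2-N}E(D^2v)^+ .
$$
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(|x|^{2-N}dx)$ and put
$$
\mathcal D(v)=\|\Delta v\|^2-\kappa_N^2\|D^2v\|^2 .
$$
Write $v=\sum_n v_n$ with $v_n(\rho\,\cdot)\in\mathcal H_n$. By (\ref{id}), both $\|\Delta v\|^2$ and $\|D^2v\|^2$ are the sums of the corresponding quantities for the $v_n$.

Take $\Psi=(\rho^2+\eps^2)^{1-N/2}$. The function $G=-\rho^{N-1}\Psi'$ increases from $0$ to $N-2$, and $\Delta\Psi=-\rho^{1-N}G'$. For $v_0$ the right hand side of (\ref{id}) is non-positive. For $n\ge1$ write $v_n=\rho\,g(\rho)$, with $g$ taking values in $\mathcal H_n$, and set $\nu_n=\lambda_n-(N-1)$. After an integration by parts, the right hand side of (\ref{id}) becomes
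$$
\int_0^\infty\Big[\nu_n\Big(\frac G\rho-G'\Big)|g|^2-(N-1)\,G\rho\,|g'|^2\Big]d\rho .
$$
Since $\nu_1=0$, letting $\eps\to0$ gives $\|D^2v_n\|\le\|\Delta v_n\|$ for $n=0,1$.

For $n\ge2$ we have $g=O(\rho)$ at the origin. With $f_n(s)=g(e^s)$ we obtain
\begin{align*}
\|D^2v_n\|^2&\le\|\Delta v_n\|^2+(N-2)\nu_n\int_\R|f_n|^2,\\
\|\Delta v_n\|^2&=\int_\R|f_n''+Nf_n'-\nu_nf_n|^2=\int_\R|f_n''|^2+(N^2+2\nu_n)|f_n'|^2+\nu_n^2|f_n|^2 .
\end{align*}
Therefore
$$
\mathcal D(v_n)\ge\frac{N-2}{2N-1}\int_\R|f_n''|^2+(N^2+2\nu_n)|f_n'|^2+\nu_n(\nu_n-N-1)|f_n|^2 .
$$
Now $\nu_2=N+1$, and $\nu_n\ge2(N+1)$ for $n\ge3$. It follows that
\begin{equation}\label{deficit}
\|D^2(v-v_2)\|^2+\int_\R|f_2'|^2+|f_2''|^2\le C\,\mathcal D(v).
\end{equation}

For $Y\in\mathcal H_2$ let $H[Y](\omega)$ be the Hessian at $\omega$ of the function $|x|\,Y(x/|x|)$. By (\ref{deficit}),
$$
D^2v=M+K,\qquad M=\rho^{-1}H[f_2(\log\rho)](\omega),\qquad\|K\|^2\le C\,\mathcal D(v).
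$$
We claim that $E(H[Y])$ does not vanish identically when $Y\ne0$. If $Y=A\omega\cdot\omega$, with $A$ symmetric and traceless, then
$$
\tr H[Y]=-(N+1)Y,\qquad|H[Y]|^2=4|A|^2-8|A\omega|^2+(N+7)Y^2 .
$$
So $E(H[Y])\equiv0$ means that
$$
|x|^2\big(|A|^2|x|^2-2|Ax|^2\big)=\tfrac12(N^2-4)(Ax\cdot x)^2 .
$$
The polynomial $|x|^2$ is irreducible, so it divides $Ax\cdot x$. Hence $A=0$, which proves the claim.

As $\mathcal H_2$ is finite dimensional, the claim yields $\int|x|^{2-N}|E(M)|\ge c\|M\|^2$. Consequently
$$
\int|x|^{2-N}|E(D^2v)|\ge\frac c2\|M\|^2-C\|K\|^2\ge c'\|D^2v\|^2-C'\mathcal D(v).
$$
Finally, $0\le\mathcal D(v)=\int|x|^{2-N}E(D^2v)$. Thus both $\mathcal D(v)$ and the left hand side are bounded by $2\int|x|^{2-N}E(D^2v)^+$.
\end{proof}

\subsection{Interior regularity}

Part (i) of the next theorem is essentially due to Cordes. We include its proof because it identifies the exponents whose optimality is our main concern.

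\begin{theorem}\label{reg}
Let $u$ be a solution of (\ref{eq}) and assume (\ref{C}).
\begin{itemize}
\item[(i)] There exist $\alpha>1/2$ and $p>6$, depending only on $N$ and $\kappa$, such that $u\in C^\alpha_{loc}\cap W^{1,p}_{loc}$.
\item[(ii)] If $\kappa^2<\kappa_N^2+\eps_N$, then $u\in C^{1,\beta}_{loc}$ for some $\beta=\beta(N,\kappa)>0$.
\end{itemize}
\end{theorem}

\begin{proof}
The equation gives $|\Delta u|\le\kappa|D^2u|$. Let $j=3$ in case (i) and $j=2$ in case (ii). For $B(x_0,2R)\Subset\Omega$ set
$$
\Phi(\rho)=\int_{B(x_0,\rho)}|x-x_0|^{j-N}|D^2u|^2 .
$$
By Fubini's theorem, $\Phi(2R)<\infty$ for almost every $x_0$. Fix such a point and let $\rho\le R$.

Let $v=\zeta(u-\ell)$, where $\zeta$ is a standard cut-off between $B(x_0,\rho)$ and $B(x_0,2\rho)$ and $\ell$ is affine. By Poincar\'e's inequality, $\ell$ can be chosen so that $\int|D^2v|^2\le C\int|D^2u|^2$, both integrals being taken over the annulus. Since the weight is in $A_2$, Lemmas \ref{w3} and \ref{w2} extend to $v$ by mollification. In $B(x_0,\rho)$ we have
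$$
(\Delta v)^2\le\kappa^2|D^2v|^2,\qquad E(D^2v)^+\le(\kappa^2-\kappa_N^2)^+|D^2v|^2 .
$$
Hence the contribution of this ball can be absorbed, and in both cases
$$
\Phi(\rho)\le C\big(\Phi(2\rho)-\Phi(\rho)\big).
$$
Widman's hole filling argument \cite{widman} gives $\Phi(\rho)\le C(\rho/R)^{2\eps}\Phi(R)$ for some $0<\eps<1/2$. Moreover, the last display bounds $\Phi(R)$ by $CR^{j-N}\int_{B(x_0,2R)}|D^2u|^2$. Thus
\begin{equation}\label{morrey}
\int_{B(x_0,\rho)}|D^2u|^2\le K\rho^{N-j+2\eps},
\end{equation}
locally uniformly for almost every $x_0$, and then for every $x_0$ by continuity.

If $j=2$, Morrey's theorem gives $\nabla u\in C^\eps_{loc}$. If $j=3$, Poincar\'e's inequality on dyadic balls shows that the mean of $|\nabla u|$ on $B(x_0,\rho)$ is $O(\rho^{\eps-1/2})$. So $u\in C^{1/2+\eps}_{loc}$, again by Morrey's theorem.

For the last assertion we use a theorem of Adams \cite{adams}. If $g$ has compact support and $\int_{B(x,\rho)}g^2\le K\rho^{N-\nu}$ for all balls, with $2<\nu\le N$, then $|x|^{1-N}*g\in L^{2\nu/(\nu-2)}$. By (\ref{morrey}) it applies locally to $g=|D^2u|$, with $\nu=3-2\eps$, and $2\nu/(\nu-2)>6$.
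\end{proof}

\section{Optimality of the exponents}

We can now state the main result.

\begin{theorem}\label{main}
Let $1/2<\alpha<1$. There exist $\kappa<1$, coefficients $a\in C^\infty(\R^3\setminus\{0\})$ satisfying (\ref{C}), and a non-zero solution $u\in W^{2,2}_{loc}(\R^3)\cap C^\infty(\R^3\setminus\{0\})$ of (\ref{eq}) such that
\begin{equation}\label{selfsim}
u(rOx)=r^\alpha u(x),\qquad x\in\R^3,
\end{equation}
for some $0<r<1$ and some orthogonal matrix $O$.
\end{theorem}

\begin{corollary}\label{cor}
Let $N\ge3$, $1/2<\beta\le1$ and $p>6$. There exists $\kappa<1$ with the following properties.
\begin{itemize}
\item[(i)] Some equation satisfying (\ref{C}) has a solution in $\R^N$ which belongs neither to $C^\beta$ nor to $W^{1,p}$ in any neighbourhood of the origin.
\item[(ii)] There is a sequence of smooth solutions of equations with smooth coefficients satisfying (\ref{C}), which is bounded in $L^\infty(B_2)\cap W^{2,2}(B_2)$ and unbounded both in $C^\beta(B_1)$ and in $W^{1,p}(B_1)$.
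\end{itemize}
\end{corollary}

\begin{remark}
Let $\kappa_N^*$ be the supremum of all $\kappa$ for which every solution under (\ref{C}) is locally Lipschitz. Theorem \ref{reg} (ii) and Corollary \ref{cor} give
$$
\kappa_N<\kappa_N^*<1\qquad\text{for every }N\ge3,
$$
whereas $\kappa_2=\kappa_2^*=1$.
\end{remark}

As in \cite{safonov}, we construct the function first and read off the coefficients from its Hessian. For a symmetric $3\times3$ matrix set $\sigma(M)=\frac12\big((\tr M)^2-|M|^2\big)$. If $M'$ is a $2\times2$ block, then
\begin{equation}\label{block}
\sigma\begin{pmatrix}M'&z\\ z^T&m\end{pmatrix}=m\tr M'-|z|^2+\det M' .
\end{equation}
We call a function $u\in C^2(\R^3)$ \emph{admissible} if $\sigma(D^2u)<0$ at every point. The basic example is
$$
q(x)=x_1x_2,\qquad\sigma(D^2q)=-1 .
$$
The following proposition is proved in Section 4.

\begin{proposition}\label{basic}
Let $1/2<\alpha<1$. There exist an admissible function $U$, an affine function $\ell$ and a similarity $Tx=\bar x+rOx$, with $0<r<1$ and $T\overline{B_1}\subset B_1$, such that
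$$
U-q\in C_c^\infty(B_1),\qquad U\circ T=\ell+r^\alpha q\quad\text{in }B_1 .
$$
\end{proposition}

It remains to iterate this modification on smaller and smaller balls. This is a standard device, see for instance \cite{afs}.

\begin{proof}[Proof of Theorem \ref{main}]
The range of $D^2U$ is a compact subset of $\{\sigma<0\}$. Hence there is $\kappa<1$ such that $U$ satisfies
\begin{equation}\label{cone}
D^2u\ne0,\qquad|\Delta u|\le\kappa|D^2u| .
\end{equation}
Let $\varphi=U-q$ and
$$
u_n=q+\sum_{j=0}^{n-1}r^{\alpha j}\,\varphi\circ T^{-j}.
$$
Then $u_{n+1}=U$ outside $TB_1$, and $u_{n+1}\circ T=\ell+r^\alpha u_n$ in $B_1$. By induction every $u_n$ satisfies (\ref{cone}).

The Hessian of the $j$-th term has $L^2$ norm $Cr^{(\alpha-1/2)j}$. So $u_n$ converges, in $W^{2,2}_{loc}$ and uniformly, to a function $u$. The sum is locally finite away from the fixed point of $T$. Therefore $u$ is smooth and satisfies (\ref{cone}) outside this point, and $u\circ T=\ell+r^\alpha u$ in $B_1$.

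Move the origin to the fixed point, so that $T=rO$. The eigenvalues of the map $\ell_0\mapsto\ell_0\circ T$ on affine functions have modulus $1$ or $r$. Hence there is an affine $\ell_0$ with $\ell_0\circ T-r^\alpha\ell_0=\ell$. The function $u-\ell_0$ satisfies (\ref{selfsim}) in a ball which contains the origin and is mapped into itself by $T$. We extend it to $\R^3$ by (\ref{selfsim}) and call it again $u$. The extension satisfies (\ref{cone}) outside the origin. Finally set
\begin{equation}\label{coeff}
a=I-\frac{\Delta u}{|D^2u|^2}\,D^2u .
\end{equation}
Then $\sum a_{ij}D_{ij}u=0$ and $|a-I|=|\Delta u|/|D^2u|\le\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $\alpha>1/2$ with $\alpha<\beta$ and $p(1-\alpha)\ge3$, and let first $N=3$. By (\ref{selfsim}), $u(0)=0$ and $u(T^jx)=r^{\alpha j}u(x)$. So $u$ is not $C^\beta$ near the origin. The integral of $|\nabla u|^p$ over $T^j(B_1\setminus TB_1)$ is a positive constant times $r^{j(3-p(1-\alpha))}$, and the sum of these numbers diverges. This proves (i).

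For (ii) take the smooth functions $u_n$ of the previous proof, with the coefficients (\ref{coeff}). They converge in $L^\infty\cap W^{2,2}$ to a function which is neither in $C^\beta(B_1)$ nor in $W^{1,p}(B_1)$.

If $N>3$, regard the same functions as independent of $x_4,\dots,x_N$. Conditions (\ref{cone}) and formula (\ref{coeff}) are unchanged.
\end{proof}

\section{Construction of the basic function}

In this section we prove Proposition \ref{basic}. Let $\gamma=2-\alpha<3/2$, and fix $0<\theta<1/2$ and $0<\delta<1$ such that
\begin{equation}\label{param}
\frac{1+\theta-\delta}{1+\delta}>\gamma .
\end{equation}
We set
$$
\mu=1-2\theta,\qquad L=\frac8\mu,\qquad Q=\Big(-\frac{\pi L}2,\frac{\pi L}2\Big)^2,\qquad Q^*=[-\pi L,\pi L]^2 .
$$
The construction depends on a small parameter $\tau$, the thickness of the layer, which is chosen last. The constants $C,c$ may depend on objects already fixed. They never depend on $\tau$ or on a parameter which is still to be chosen.

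\subsection{The helicoid}

Let $Z(x)=x_2\cos x_3-x_1\sin x_3$. The helicoid $\Sigma=\{Z=0\}$ is parametrized by
$$
X(y)=(\sinh y_1\cos y_2,\ \sinh y_1\sin y_2,\ y_2),\qquad y\in\R^2 .
$$
Its metric is $k^{-1}|dy|^2$ and its principal curvatures are $\pm k$, where
$$
k=k(y)=\cosh^{-2}y_1 .
$$
On $\Sigma$ we have $|\nabla Z|=\cosh y_1$, and we take the normal $\mathbf n=\nabla Z/|\nabla Z|$. For small $t_0\le1$, the formula $x=X(y)+t\,\mathbf n(y)$ defines coordinates on $Q^*\times[-t_0,t_0]$. Below, $\nabla_y$, $D_y^2$ and $\Delta_y$ are the flat operators in the variable $y$. Set
\begin{align*}
\cM[u]&=u_{tt}\,\Delta_yu-2k\,t\,u_{tt}u_t-k\,u_t^2,\\
\cR[u]&=|\nabla_yu|+|D_y^2u|,\\
\cE[u]&=\big(|u_t|+|tu_{tt}|\big)\big(\cR[u]+|tu_t|\big)+\cR[u]^2 .
\end{align*}
By Proposition \ref{fermi}, if $t_0$ is small enough then every $C^2$ function satisfies
\begin{equation}\label{key}
k^{-1}\sigma(D^2u)\le\cM[u]-\tfrac34|\nabla_yu_t|^2+C\,\cE[u]\qquad\text{in }Q^*\times[-t_0,t_0].
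\end{equation}
Note that $k\ge c>0$ on $Q^*$.

The first step is to modify a multiple of $q$ so that it coincides with the signed distance near a large piece of $\Sigma$.

\begin{lemma}\label{embed}
There exist $\eps_1>0$, $0<t_1\le t_0$ and a smooth admissible function $u_1$ such that $u_1-\eps_1q$ has compact support and $u_1=t$ in $\overline Q\times[-t_1,t_1]$.
\end{lemma}

\begin{proof}
Choose $R\ge1$ such that $B_R$ contains the coordinate region, and write $x'=(x_1,x_2)$. Let $\zeta\in C_c^\infty(B_{2R})$ be equal to $1$ on $B_R$. Let $b\in C_c^\infty(\R;\R^2)$ satisfy $b(s)=(-\sin s,\cos s)$ for $|s|\le2R$.

By (\ref{block}), $\sigma(D^2Z)=-1$. So we can fix $\eps_1>0$ such that $Z+\eps_1(1-\zeta)q$ has $\sigma<0$ on $\overline{B_{2R}}$. Given $\eta>0$, take a logarithmic cut-off $\xi\in C_c^\infty(\R^2)$ with
$$
0\le\xi\le1,\qquad\xi=1\ \text{ for }|x'|\le2R,\qquad|x'||\nabla\xi|+|x'|^2|D^2\xi|\le\eta,
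$$
and put
$$
u_0=\eps_1(1-\zeta)q+\xi(x')\,b(x_3)\cdot x' .
$$
In $B_{2R}$ this function is $Z+\eps_1(1-\zeta)q$. Outside $B_{2R}$, its Hessian with respect to $x'$ differs from that of $\eps_1q$ by $O(\eta/(1+|x'|))$, and $|D_{33}u_0|\le C|x'|$. Hence (\ref{block}) gives $\sigma(D^2u_0)\le-\eps_1^2+C\eta$ there. For small $\eta$ the function $u_0$ is admissible, and $u_0=Z$ in $B_R$.

In the coordinate region we have $Z=t\,\phi(y,t)$, with $\phi$ smooth and $\phi(y,0)=\cosh y_1\ge1$. Let $0\le\zeta_1(y)\le1$ be a cut-off supported in the interior of $Q^*$ and equal to $1$ on $\overline Q$. Given $0<\eta'<t_0$, let $0\le\xi_1(t)\le1$ be supported in $|t|<\eta'$, equal to $1$ near $0$, and such that $|t\xi_1'|+|t^2\xi_1''|\le\eta'$. Set
$$
u_1=u_0+\zeta_1\xi_1\,t\,(1-\phi).
$$
In $Q^*\times[-\eta',\eta']$ we have
$$
1-C\eta'\le\partial_tu_1\le C,\qquad|t\,\partial_{tt}u_1|\le C\eta',\qquad\cR[u_1]\le C|t| .
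$$
By (\ref{key}), $k^{-1}\sigma(D^2u_1)\le-k+C\eta'$ in this set, and this is negative for small $\eta'$. Finally, $u_1=t$ where $\zeta_1\xi_1=1$.
\end{proof}

\subsection{A steep layer}

Define
$$
\chi(y)=(\cosh y_1)^{-\mu}\cos^8\frac{y_1}L\,\cos^8\frac{y_2}L\quad\text{in }Q,\qquad\chi=0\quad\text{outside }Q .
$$
Then $\chi\in C^7(\R^2)$ and $0\le\chi\le1$. In $Q$ let $\psi=-\log\chi$ and $J=\tan^2(y_1/L)+\tan^2(y_2/L)$. Since $\tanh y_1$ and $\tan(y_1/L)$ have the same sign,
$$
|\nabla\psi|^2\ge\mu^2(1-k)+\frac{64}{L^2}J,\qquad\Delta\psi=\mu k+\frac8{L^2}(2+J)>0 .
$$
Recalling that $8/L^2=\mu^2/8$, we get
\begin{equation}\label{psi}
\frac14|\nabla\psi|^2-\frac12\Delta\psi+\mu k\ \ge\ \frac{\mu^2}4(1-k)+\frac\mu2k-\frac{\mu^2}8\ \ge\ \frac{\mu^2}8 .
\end{equation}
This is the inequality which makes the lateral cut-off possible. We also have
\begin{equation}\label{psi2}
|\nabla\psi|+|\nabla\psi|^2+|D^2\psi|\le C\chi^{-1/4}.
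\end{equation}

Let $V$ be the odd function with $V'(s)=(1+s^2)^{-\theta/2}$. For $0<\eps,\tau<1$ set
$$
\Lambda=\eps\tau^{-\theta},\qquad v(y,t)=\Lambda\tau\,V\Big(\frac{\chi(y)\,t}\tau\Big).
$$
The function $v$ is of class $C^7$ and vanishes to second order where $\chi=0$.

\begin{lemma}\label{layer}
There exist $\eps>0$, $0<t_2\le t_1$ and a cut-off $\xi_2\in C_c^\infty(-t_2,t_2)$, equal to $1$ for $|t|\le t_2/2$, such that
$$
u_2=u_1+\xi_2(t)\,v
$$
is admissible for every $0<\tau<1$.
\end{lemma}

\begin{proof}
We only need to consider points with $y\in Q$. Put $s=\chi t/\tau$ and
$$
P=v_t=\Lambda\chi V'(s)>0,\qquad\vartheta=-\frac{sV''(s)}{V'(s)}=\frac{\theta s^2}{1+s^2}\in[0,\theta].
$$
Direct differentiation gives
\begin{gather*}
t\,v_{tt}=-\vartheta P,\qquad\nabla_yv=-tP\,\nabla\psi,\qquad\nabla_yv_t=-(1-\vartheta)P\,\nabla\psi,\\
D_y^2v=tP\,\big[(1-\vartheta)\nabla\psi\otimes\nabla\psi-D^2\psi\big].
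\end{gather*}
Since $V'(s)\le|s|^{-\theta}$ and $|V(s)|\le2|s|^{1-\theta}$, we have
\begin{equation}\label{small}
|v|+|t|P\le3\eps(\chi|t|)^{1-\theta}\le3\eps\chi^{1/2}.
\end{equation}
Together with (\ref{psi2}), this yields $\cR[v]\le C\eps$. Hence
$$
\cE[t+v]\le C(\eps+|t|)(1+P)^2 .
$$

For the main term we compute
$$
\cM[t+v]=-\vartheta P^2\big[(1-\vartheta)|\nabla\psi|^2-\Delta\psi\big]-k(1+P)\big(1+(1-2\vartheta)P\big).
$$
Using $\Delta\psi>0$, $\vartheta\le1/2$ and $1-2\vartheta\ge\mu$, we obtain
\begin{equation}\label{Mv}
\cM[t+v]\le-k-P^2\Big[\vartheta(1-\vartheta)|\nabla\psi|^2-\frac12\Delta\psi+\mu k\Big].
\end{equation}
Since $\vartheta(1-\vartheta)+\frac34(1-\vartheta)^2\ge\frac14$, inequalities (\ref{key}), (\ref{psi}) and (\ref{Mv}) give
$$
k^{-1}\sigma\big(D^2(t+v)\big)\le-k-\frac{\mu^2}8P^2+C(\eps+|t|)(1+P)^2 .
$$
We can therefore fix $t_2$ such that the right hand side is negative for $|t|\le t_2$, for all sufficiently small $\eps$ and for all $\tau$. Then we fix $\xi_2$.

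In the region $t_2/2\le|t|\le t_2$, the formulas above, (\ref{psi2}) and (\ref{small}) show that $v$ and its derivatives up to order two are bounded by $C\eps$. Since $\sigma(D^2u_1)\le-c$ in this region, $u_2$ is admissible once $\eps$ is small.
\end{proof}

From now on $\eps$ is fixed, so that $\Lambda\to\infty$ as $\tau\to0$.

\subsection{Concentration at a point}

At $y=0$ we have $\chi=1$ and $\mu k-\frac12\Delta\psi=\frac\mu2-\frac{\mu^2}8\ge\frac{3\mu}8$. Fix $0<\rho_0<1$ such that
\begin{equation}\label{rho0}
\chi\ge\frac12,\qquad\mu k-\frac12\Delta\psi\ge\frac\mu4\qquad\text{for }|y|\le\rho_0 .
\end{equation}
Let $\zeta_2(y)$ be a cut-off supported in $|y|<\rho_0$ and equal to $1$ for $|y|\le\rho_0/2$. Set
$$
h(y)=\zeta_2(y)\,(|y|^2+\tau^2)^{\delta/2},\qquad H(y)=(|y|^2+\tau^2)^{\delta/2-1}.
$$
Since
$$
\Delta(|y|^2+\tau^2)^{\delta/2}=\delta(|y|^2+\tau^2)^{\delta/2-2}(2\tau^2+\delta|y|^2),
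$$
we have, for $|y|\le\rho_0$,
\begin{equation}\label{h}
|h|\le C,\qquad|\nabla h|+|D^2h|\le CH,\qquad\Delta h\ge\delta^2H-C,\qquad\tau^2H\le\tau^\delta .
\end{equation}
Fix an odd function $W\in C_c^\infty(-1,1)$ with $W'(0)=1$ and $W(s)\ge0$ for $s\ge0$. Note that $|W(s)|+|W''(s)|\le C|s|$. For $\eta>0$ put
$$
w(y,t)=\eta\,\Lambda\tau\,W(t/\tau)\,h(y).
$$

\begin{lemma}\label{point}
There exists $\eta>0$ such that $u_3=u_2+w$ is admissible for all sufficiently small $\tau$.
\end{lemma}

\begin{proof}
We work in the set $|y|\le\rho_0$, $|t|\le\tau$, which contains the support of $w$. We assume that $\tau\le t_2/2$ and $\Lambda\ge1$, so that $u:=u_2=t+v$ there. In this proof $s=t/\tau$ and $W=W(s)$.

By (\ref{rho0}) we have $\Lambda/4\le P\le\Lambda$. So (\ref{Mv}) and (\ref{rho0}) give
$$
\cM[u]\le-c\Lambda^2 .
$$
Moreover $u_{tt}=\Lambda\chi^2V''(\chi s)/\tau$ and $V''(s)=-\theta s(1+s^2)^{-1-\theta/2}$. Hence
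$$
c\,\frac{\Lambda|s|}\tau\le-u_{tt}\operatorname{sgn}s\le C\,\frac{\Lambda|s|}\tau,\qquad|u_t|\le2\Lambda,\qquad\cR[u]\le C\Lambda\tau .
$$
By (\ref{h}), the perturbation satisfies
$$
|w_{tt}|\le C\eta\,\frac{\Lambda|s|}\tau,\qquad|w_t|\le C\eta\Lambda,\qquad\cR[w]\le C\eta\Lambda\tau|W|H .
$$

For small $\eta$, the derivative $(u+w)_{tt}$ obeys the same two-sided bound as $u_{tt}$. Since $sW\ge0$, the lower bound for $\Delta h$ yields
$$
(u+w)_{tt}\,\Delta_yw\le-c\,\eta\Lambda^2\,sWH+C\eta\Lambda^2 .
$$
All the other terms of $\cM[u+w]-\cM[u]$ are bounded by $C\eta\Lambda^2$. We can therefore fix $\eta$ so small that
\begin{equation}\label{Mw}
\cM[u+w]\le-c\,\Lambda^2(1+sWH),
\end{equation}
where $c$ now depends on $\eta$.

It remains to estimate the error. From $W^2\le CsW$ and (\ref{h}) we get
$$
(\tau WH)^2\le C\tau^\delta\,sWH,\qquad\tau|W|H\le C\tau^{\delta/2}(1+sWH).
$$
Consequently
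$$
\cE[u+w]\le C\Lambda^2\big(\tau+\tau|W|H+(\tau WH)^2\big)\le C\tau^{\delta/2}\Lambda^2(1+sWH).
$$
Discarding the gradient term in (\ref{key}) and using (\ref{Mw}), we conclude that $\sigma(D^2u_3)<0$ when $\tau$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{basic}}

Let $x_*\in\Sigma$ be the point with coordinates $y=(\tau,0)$, $t=0$. Let $e$ be the unit tangent vector at $x_*$ in the direction of $y_1$, and set
$$
q_*(x)=\big(e\cdot(x-x_*)\big)\big(\mathbf n\cdot(x-x_*)\big),\qquad\lambda=2^{\delta/2-1}\delta\,\eta\,\Lambda\,\tau^{\delta-1},
$$
where $\mathbf n$ is the normal at $x_*$.

Near $x_*$ the function $u_3=t+v+w$ is odd in $t$. On $t=0$ we therefore have
$$
u_3=\partial_{tt}u_3=0,\qquad\partial_tu_3=1+\Lambda\chi+\eta\Lambda h .
$$
At $x_*$ we have $\eta\Lambda\nabla h=(\lambda,0)$ and $k=1+O(\tau^2)$. Formula (\ref{blocks}) of Appendix A then gives
$$
|D^2u_3(x_*)-\lambda D^2q_*|\le C\Lambda=C\tau^{1-\delta}\lambda .
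$$
For $|y|\le2\tau$ and $|t|\le\tau$, the function $u_3$ is smooth, and its derivatives of order $j=1,2,3$ with respect to $(y,t)$ are bounded by $C\Lambda\tau^{1-j}$. Hence $|D^3u_3|\le C\Lambda\tau^{-2}$ in $B(x_*,c\tau)$. Putting $\varrho=c_1\tau^{1+\delta}$, we obtain
$$
|D^2u_3-\lambda D^2q_*|\le C(c_1+\tau^{1-\delta})\lambda\qquad\text{in }B(x_*,2\varrho).
$$

Let $\ell_*$ be the first order Taylor polynomial of $u_3$ at $x_*$. Let $\zeta_3\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$, and set
$$
u_4=u_3-\zeta_3\Big(\frac{x-x_*}\varrho\Big)\,(u_3-\ell_*-\lambda q_*).
$$
By Taylor's formula, $u_4$ satisfies the same estimate as $u_3$ in $B(x_*,2\varrho)$, with a larger constant. Since $\sigma(D^2q_*)=-1$, we can fix $c_1$ so that $u_4$ is admissible for all small $\tau$. Moreover
$$
u_4=\ell_*+\lambda q_*\quad\text{in }B(x_*,\varrho),\qquad u_4=\eps_1q\quad\text{outside }B_{R_1},
$$
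where $R_1\ge1$ does not depend on $\tau$.

Next we mollify $u_4$ with a radial kernel of very small support. The result $u_5$ is smooth. It is admissible, because $D^2u_4$ is uniformly continuous and has compact range in $\{\sigma<0\}$. Harmonic polynomials are unchanged by the mollification, so the two identities above hold for $u_5$ in $B(x_*,\varrho/2)$ and outside $B_{R_1+1}$. With $R_2=R_1+2$, let
$$
U(x)=\frac{u_5(R_2x)}{\eps_1R_2^2},\qquad\bar x=\frac{x_*}{R_2},\qquad r=\Big(\frac\lambda{\eps_1}\Big)^{-1/\gamma}.
$$
Then $U$ is admissible and $U-q\in C_c^\infty(B_1)$.

We have $\lambda=c\,\tau^{-(1+\theta-\delta)}$ and $\varrho=c_1\tau^{1+\delta}$. By (\ref{param}), we may therefore choose $\tau$ so small that $r\le\varrho/(2R_2)$ and $|\bar x|+r<1$. Let $O$ be the orthogonal matrix with columns $e$, $\mathbf n$, $e\times\mathbf n$, and let $Tx=\bar x+rOx$. Then, in $B_1$,
$$
U\circ T=\ell+\frac\lambda{\eps_1}\,r^2q=\ell+r^{2-\gamma}q=\ell+r^\alpha q
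$$
for some affine function $\ell$. This completes the proof. \qed

\appendix
\section*{Appendix A: The Hessian in normal coordinates}
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{lemma}{0}

We keep the notation of Subsection 4.1.

\begin{proposition}\label{fermi}
There exist $t_0>0$ and $C$ such that (\ref{key}) holds for every function $u$ of class $C^2$.
\end{proposition}

\begin{proof}
In the coordinates $(y,t)$ the Euclidean metric is $g_t+dt^2$, where $g_t$ depends smoothly on $t$ and $g_0=k^{-1}|dy|^2$. The shape operator $S_t$ of the parallel surface has eigenvalues $k/(1+kt)$ and $-k/(1-kt)$. Hence
$$
\tr S_t=-\frac{2k^2t}{1-k^2t^2},\qquad\det S_t=-\frac{k^2}{1-k^2t^2}\le-k^2 .
$$
The normal, mixed and tangential blocks of $D^2u$ are, respectively,
\begin{equation}\label{blocks}
m=u_{tt},\qquad z=\operatorname{grad}_{g_t}u_t-S_t\operatorname{grad}_{g_t}u,\qquad M'=\operatorname{Hess}_{g_t}u+u_tS_t .
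\end{equation}
The Laplace-Beltrami operator of $g_0$ is $k\Delta_y$. So, uniformly for $y\in Q^*$ and small $t$,
$$
\tr\operatorname{Hess}_{g_t}u=k\Delta_yu+O(|t|\,\cR[u]),\qquad|\operatorname{Hess}_{g_t}u|+|\operatorname{grad}_{g_t}u|\le C\,\cR[u].
$$
It follows that, if $t_0$ is small enough,
\begin{align*}
m\tr M'&\le k\,u_{tt}\Delta_yu-2k^2\,t\,u_{tt}u_t+C|tu_{tt}|\big(\cR[u]+|tu_t|\big),\\
|z|^2&\ge\tfrac34\,k\,|\nabla_yu_t|^2-C\,\cR[u]^2,\\
\det M'&\le-k^2u_t^2+C\big(|u_t|\,\cR[u]+\cR[u]^2\big).
\end{align*}
Inserting these bounds in (\ref{block}) and dividing by $k$, we obtain (\ref{key}).
\end{proof}

\end{document}
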